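\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\half}{\tfrac12}
\newcommand{\tenth}{\tfrac1{10}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Exponential Mixing for Analytic Axiom A Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Axiom A flow, Mixing rates, Temporal distance, Separate analyticity.}
\subjclass[2020]{Primary: 37A25; Secondary: 37D20, 37C30}

\begin{abstract}
We consider basic sets of real-analytic flows whose stable and unstable slices lie in no analytic hypersurface, a condition which is automatic in dimension three.
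We prove that Ruelle's obstruction to exponential mixing is the only one: either the roof function is cohomologous to a locally constant function and no equilibrium state mixes exponentially, or every equilibrium state with H\"older potential mixes exponentially.
The dimension is arbitrary and no regularity is required of the stable or unstable lamination.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi_t$ be a real-analytic flow and let $\Lambda$ be a basic set, that is, a compact, locally maximal, transitive hyperbolic set which contains no equilibrium and is not a single orbit.
Write $W^u$ and $W^s$ for the strong unstable and stable leaves.
Our standing assumption is that $\Lambda$ is \emph{nondegenerate}: for some periodic point $p\in\Lambda$,
\begin{equation}\label{eq:nd}
\parbox{0.82\textwidth}{no nonempty open subset of $\Lambda\cap W^u(p)$ or of $\Lambda\cap W^s(p)$ is contained in a real-analytic hypersurface of its leaf.}
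\end{equation}
Here a hypersurface is the zero set of a nonzero analytic function on a connected open set.
The condition is automatic for a leaf of dimension one and for a leaf contained in $\Lambda$.
In particular it holds for all basic sets of three-dimensional flows and for all transitive Anosov flows.

Equilibrium states are always taken with respect to H\"older potentials.
Such a measure $\mu$ is \emph{exponentially mixing} if, for each $\varrho\in(0,1]$, there are $C,c>0$ with
\[
\Bigl|\int F_1\cdot F_2\circ\phi_t\,d\mu-\int F_1\,d\mu\int F_2\,d\mu\Bigr|\le Ce^{-ct}\|F_1\|_{C^\varrho}\|F_2\|_{C^\varrho}
\]
for all $F_1,F_2\in C^\varrho(\Lambda)$ and $t\ge0$.
Bowen and Ruelle~\cite{BR} asked whether mixing basic sets have this property.
Ruelle~\cite{Ru} showed that it fails when the roof function of the Markov coding is locally constant, and this happens for some real-analytic horseshoes.
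What remains of the question is whether anything else can go wrong.

The positive results which followed Dolgopyat~\cite{Do} mostly require transverse regularity of a strong lamination.
When the stable foliation is smooth, the return map is a hyperbolic skew product, and one can work on an expanding quotient and lift the result using the regularity of the disintegration~\cite{AGY,BM}.
This gives exponential mixing for open sets of attractors and Anosov flows~\cite{ABV,BW}.
For fractal basic sets, Stoyanov~\cite{St} assumes Lipschitz stable holonomies together with conditions on distortion and nonintegrability.
The closest antecedent of our statement is due to Naud~\cite{Na}, who treats analytic one-dimensional expanding maps on Cantor sets, with roof functions depending only on the expanding coordinate.
Transverse regularity has been dispensed with for contact Anosov flows~\cite{Li,St2,Wu} and, by Tsujii and Zhang~\cite{TZ}, for smooth Anosov flows in dimension three.
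For general basic sets, superpolynomial mixing is known to be open and dense~\cite{FMT}.

We show that for nondegenerate analytic basic sets nothing else can go wrong.
\emph{Every equilibrium state is exponentially mixing, unless the roof function is cohomologous to a locally constant function, in which case none is} (Theorem~\ref{thm:main}).
This appears to be new already for horseshoes in dimension three.

The main difficulty is that the temporal distance function, which measures nonintegrability, is only H\"older and is defined only on $\Lambda$.
One might expect that it could vanish to infinite order on the diagonal without vanishing near it.
We prove that it cannot (Theorem~\ref{thm:gap}).
The reason is an extension theorem for functions which are analytic along the two laminations.
It is an analogue, for fractal sets, of results of Journ\'e~\cite{Jo} and de la Llave~\cite{dlL}, and its starting point is the interpolation argument of Bernstein and Siciak~\cite{Sic}.

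Several ideas come from earlier work on mixing.
The use of jets of stable leaves, of a Journ\'e type theorem in the degenerate case, and of a scale adapted to the frequency follows~\cite{TZ}.
Cancellation on rectangles of many shapes appears in~\cite{DJ,Wu}.
Wu~\cite{Wu} also uses finite rank approximation, compactness for functions of plaques, and the counting of good steps along paths.
The cancellation mechanism itself is Dolgopyat's.

In Section~\ref{sec:seg} we complexify the Markov coding.
Section~\ref{sec:small} turns~\eqref{eq:nd} into a quantitative estimate, which is used in Section~\ref{sec:sep} to prove the extension theorem.
The dichotomy for the temporal distance is obtained in Section~\ref{sec:temp}.
In Section~\ref{sec:crit} we find many scales at which cancellation can take place, and Section~\ref{sec:mix} contains the main theorem.

\section{Complex orbit segments}\label{sec:seg}

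Here we fix notation and recall some standard constructions; condition~\eqref{eq:nd} is not needed.
Let $U\subset\C^{d_u}$ and $V\subset\C^{d_s}$ be the open unit polydiscs, where $d_u,d_s$ are the dimensions of the strong leaves.
Distances are measured in the maximum norm.
The letters $C,c$ denote positive constants which may change from line to line.

Take a Markov family~\cite{Bo} lying in analytic transverse discs.
Pass to a high power of the subshift, restrict to a cyclic component, and use long central blocks as new letters.
Around each new rectangle place a small chart, still much larger than the rectangle, with axes along the unstable and stable directions.
After complexifying and rescaling, the Poincar\'e maps are $C^1$ close to strongly hyperbolic linear maps.

In this way we obtain a mixing subshift of finite type $(\Sigma,\sigma)$ and, for each allowed pair of letters, a Poincar\'e map $f$ and a flight time $\tau$ with the following properties.
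The maps $f$, $f^{-1}$, $\tau$ are holomorphic and bounded on $3(U\times V)$, and $\operatorname{Lip}\tau\le\tenth$.
For points of $2(U\times V)$,
\[
f(x,y)=(x',y')\quad\text{if and only if}\quad(x,y')=H(x',y),
\]
where $H:2(U\times V)\to\tenth(U\times V)$ is holomorphic and $\operatorname{Lip}H\le\tenth$.
Each $z\in\Sigma$ codes a real point $\pi z$, and we write $\tau(z)=\tau(\pi z)$.
The flow on $\Lambda$ is a finite-to-one H\"older factor of the suspension with roof function $\tau$, and each equilibrium state is the image of a suspended Gibbs measure~\cite{BR}.

All words are admissible, $|w|$ is the number of letters of $w$, and $[w]$ is its cylinder.
For $w=w_0\cdots w_n$, let $B_w$ be the set of orbit segments $(\zeta_0,\dots,\zeta_n)$ in $U\times V$ with itinerary $w$.
By the contraction principle, $B_w$ is parametrized by $(x,y)\in U\times V$, where $x$ is the first coordinate of $\zeta_n$ and $y$ is the second coordinate of $\zeta_0$.
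Moreover, two segments satisfy
\begin{equation}\label{eq:hyp}
|\zeta_j-\zeta_j'|\le10^{-(n-j)}|x-x'|+10^{-j}|y-y'|.
\end{equation}
Let $\half B_w$ correspond to $\half(U\times V)$.
Restriction embeds $B_{uwv}$ in $B_w$, and in $\half B_w$ if $u,v$ are nonempty.
Each $z\in[w]$ determines a segment, so functions on $B_w$ can be evaluated on $[w]$.
The map to $\zeta_0$ identifies $B_w$ with an open subset of the \emph{initial chart}, and has inverse derivative at most $e^{C|w|}$.

An \emph{unstable disc} is the graph, in one of the charts, of a holomorphic $1$-Lipschitz map $\gamma:U\to\half\overline V$.
These form a compact set.
If the word $v$ may follow the letter of this chart, then the graph transform along $v$ gives an unstable disc $\gamma_v$.
The inverse dynamics from $\gamma_v$ to $\gamma$ is an injective holomorphic contraction $g_{\gamma,v}:U\to\tenth U$, depending continuously on $\gamma$.
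For the empty word it is the identity.
Since $Df$ is bounded,
\begin{equation}\label{eq:inner}
g_{\gamma,v}(\half U)\supset g_{\gamma,v}(x)+e^{-C|v|}U\quad\text{for }x\in\tenth\overline U,\ |v|\ge1.
\end{equation}
Stable discs $\gamma'$ and maps $g_{\gamma',u}:V\to V$ are defined symmetrically.
The past of $z\in\Sigma$ determines an unstable disc $W^u(z)$, its future determines a stable disc $W^s(z)$, and these meet at $\pi z$.

The \emph{slice} $X(\gamma)\subset\tenth U$ is the compact set of first coordinates of the points where $\gamma$ meets the discs $W^s(z)$.
It depends continuously on $\gamma$, and for each $k$ it is the union of the sets $g_{\gamma,v}X(\gamma_v)$ with $|v|=k$.
Define $Y(\gamma')\subset\tenth V$ similarly.

If $z_0=z_0'$, let $[z,z']$ have the past of $z$ and the future of $z'$.
The \emph{temporal distance} and its size on a cylinder are
\begin{gather*}
\Delta(z,z')=\sum_{n\in\mathbb Z}\bigl\{\tau(\sigma^nz)-\tau(\sigma^n[z,z'])-\tau(\sigma^n[z',z])+\tau(\sigma^nz')\bigr\},\\
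\omega(w)=\max_{z,z'\in[w]}|\Delta(z,z')|.
\end{gather*}
The number $\omega(w)$ does not depend on the position of $w$, and~\eqref{eq:hyp} gives
\begin{equation}\label{eq:upper}
\omega(w)\le C3^{-|w|}.
\end{equation}
Adding a continuous coboundary to $\tau$ does not change $\Delta$.
In particular, if $\tau$ is cohomologous to a locally constant function then $\omega(w)=0$ for all long words.

\section{Propagation of smallness}\label{sec:small}

From now on we assume~\eqref{eq:nd}.
Statements about unstable discs have counterparts for stable discs, which we use without comment.

\begin{prop}\label{prop:small}
There exists $\kappa\in(0,1)$ such that the following hold for $\eps\in[0,1]$, with $h_k=(1-\kappa)^k$.

(a) Let $\gamma$ be an unstable disc and let $F$ be holomorphic on $U$, with $|F|\le1$ on $U$ and $|F|\le\eps$ on $X(\gamma)$.
Then $|F|\le\eps^\kappa$ on $\half U$, and $|F|\le\eps^{1-h_k}$ on $g_{\gamma,v}(U)$ for $|v|=k$.

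(b) Let $F$ be holomorphic on $B_w$, with $|F|\le1$ on $B_w$ and $|F|\le\eps$ on $[w]$.
Then $|F|\le\eps^\kappa$ on $\half B_w$, and $|F|\le\eps^{1-h_k}$ on $B_{uwv}$ for $|u|=|v|=k$.
\end{prop}

For $\psi\not\equiv-\infty$ plurisubharmonic and bounded above on $U$, set $\nu(\psi)=\sup_U\psi-\sup_{U/2}\psi$.
For $x\in\tenth U$, the supremum of $\psi$ on $x+\rho U$ is a convex function of $\log\rho$.
Comparing with $\rho=0.6$ and $\rho=0.9$ and using~\eqref{eq:inner}, we obtain for nonempty $v$
\begin{equation}\label{eq:three}
\nu(\psi)\le\sup_U\psi-\sup_U\psi\circ g_{\gamma,v}\le\sup_U\psi-\sup_{U/2}\psi\circ g_{\gamma,v}\le C|v|\,\nu(\psi).
\end{equation}

\begin{lemma}\label{lem:dense}
No slice $X(\gamma)$ is contained in a proper analytic subset of $U$.
\end{lemma}

\begin{proof}
Otherwise some holomorphic $F\not\equiv0$ vanishes on $X(\gamma)$.
After one graph transform we may suppose that $F$ is bounded.
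Let $z$ be a periodic sequence coding the orbit of $p$, and let $v^n$ be the first $n$ letters of an itinerary which eventually follows $z$.
Put $F_n=F\circ g_{\gamma,v^n}$.
By~\eqref{eq:three}, $\sum_{j<n}\nu(\log|F_j|)\le Cn$.
Hence there is a subsequence along which $\nu(\log|F_n|)$ is bounded and $\gamma_{v^n}\to W^u(z)$.
A limit of $F_n/\sup|F_n|$ is then a nonzero function vanishing on $X(W^u(z))$.
This real set contains the projection along the flow of a nonempty open subset of $\Lambda\cap W^u(p)$, contradicting~\eqref{eq:nd}.
\end{proof}

\begin{lemma}\label{lem:halve}
There exists $L$ such that for all $\gamma$ and $\psi$ there is a word $v$ with $1\le|v|\le L$ and $\nu(\psi\circ g_{\gamma,v})\le\half\nu(\psi)$.
\end{lemma}

\begin{proof}
Suppose that $(\gamma_n,\psi_n)$ is a counterexample for $L=n$, normalized so that $\sup_U\psi_n=0$ and $\nu(\psi_n)=1$.
Passing to a subsequence, $\gamma_n\to\gamma$ and $\psi_n\to\psi$ in $L^1_{\rm loc}$, with $\psi\not\equiv-\infty$ plurisubharmonic~\cite{Ho}.

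Let $\eps>0$.
By Siu's theorem~\cite{Siu}, the points where the Lelong number of $\psi$ is at least $\eps$ form a proper analytic subset of $U$.
So by Lemma~\ref{lem:dense} there exists $x\in X(\gamma)$ with $\sup_{x+\rho U}\psi\ge\eps\log\rho$ for small $\rho$.
Let $v^k$ be the first $k$ letters of an itinerary of $x$, and let $M_k=\sup_U\psi\circ g_{\gamma,v^k}$.
By~\eqref{eq:inner}, $M_k\ge-C\eps k$ for large $k$.
If $\eps$ is small, it follows that $M_{k-1}-M_{k+1}<\half$ for some $k$.

For large $n$, the sets $g_{\gamma_n,v^k}(U)$ lie in a fixed compact subset of $g_{\gamma,v^{k-1}}(U)$, and $g_{\gamma_n,v^k}(\half U)\supset g_{\gamma,v^{k+1}}(U)$.
Hartogs' lemma and the $L^1_{\rm loc}$ convergence give
$\limsup_n\nu(\psi_n\circ g_{\gamma_n,v^k})\le M_{k-1}-M_{k+1}<\half$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
(a) We may suppose that $F\not\equiv0$.
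Apply Lemma~\ref{lem:halve} repeatedly, starting from $\psi=\log|F|$.
By~\eqref{eq:three}, the supremum drops by at most $C2^{-j}\nu(\psi)$ at the $j$th step.
The domains shrink to a point of $X(\gamma)$, so $\log\eps\ge\sup_U\psi-C\nu(\psi)$ with $C>1$.
As $\sup_U\psi\le0$, this gives $\sup_{U/2}\psi\le C^{-1}\log\eps$.
The second assertion follows by applying the first $k$ times.

(b) The segments which end on a given disc $W^s(z)$ are parametrized by $y\in V$, and those belonging to $[w]$ correspond to a slice.
So $|F|\le\eps^\kappa$ on these segments when $y\in\half V$.
For fixed $y\in\half V$, the endpoints of the segments $(x,y)$ form an unstable disc, and we have just bounded $F$ on its slice.
Hence $|F|\le\eps^{\kappa^2}$ on $\half B_w$.
Replace $\kappa$ by $\kappa^2$ and iterate as before.
\end{proof}

\section{Separate analyticity}\label{sec:sep}

In this section we consider a function $q:\Sigma\to\C^N$ satisfying
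\begin{equation}\label{eq:equiv}
q(\sigma z)=A(\pi z)q(z)+a(\pi z),
\end{equation}
where, for each allowed pair $z_0z_1$, the matrices $A^{\pm1}$ and the vector $a$ are bounded and holomorphic on $U\times V$.
We say that $q$ is \emph{separately analytic} if its restriction to the sequences with the same past as $z$ is given by a holomorphic function on $W^u(z)$, likewise for futures and $W^s(z)$, and these functions are bounded uniformly in $z$.

\begin{prop}\label{prop:sep}
If $q$ is separately analytic and satisfies~\eqref{eq:equiv}, then there exists $T_1$ such that, for every $w$ of length $T_1$, the function $q$ agrees on $[w]$ with a bounded holomorphic function on $B_w$.
\end{prop}

We begin by comparing $[w]$ with a product.
Fix $z^*\in[w]$.
Let $\gamma$ be its unstable disc at the last letter of $w$, and $\gamma'$ its stable disc at the first letter.
For $z\in[w]$, let $\hat z=(\hat x,\hat y)\in B_w$ have the $x$-coordinate of $[z^*,z]$ and the $y$-coordinate of $[z,z^*]$.
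These points fill $X(\gamma)\times Y(\gamma')$, and $\hat z$ is within $C10^{-|w|}$ of $z$.

Set $\Pi_{u,v}=g_{\gamma,v}(U)\times g_{\gamma',u}(V)\subset B_w$.
Suppose that $w$ is long and $|u|,|v|\le10\sqrt{|w|}$.
If $u',v'$ are obtained by adding one letter to the outer ends of $u,v$, then
\begin{equation}\label{eq:nest}
\Pi_{u',v'}\subset B_{uwv},\qquad B_{u'wv'}\subset\Pi_{u,v}.
\end{equation}
No letter need be added to an empty word.
Indeed, the endpoint of the segment $(x,y)$ is within $C10^{-|w|}$ of $(x,\gamma(x))$, this distance grows by at most $e^{C|v|}$ along $v$, and the extra letter keeps one of the two orbits in $\tenth(U\times V)$.
The same applies at the other end.

\begin{lemma}\label{lem:straight}
There are constants $l,C$ with the following property.
Let $P\ge1$.
For $z\in[w]$, let $q^u_z$ be holomorphic on $U$ and depend only on the past of $z$, and let $q^s_z$ be holomorphic on $V$ and depend only on its future.
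Suppose that these functions are bounded by $1$ and that $|q^u_z(\hat x)-q^s_z(\hat y)|\le e^{-P}$.
Then there is a holomorphic $G$ on $\bigcup_{|u|=|v|=l}\Pi_{u,v}$ such that
\[
|G|\le C,\qquad|G(\hat z)-q^u_z(\hat x)|\le CP^Ce^{-P}\quad\text{for all }z\in[w].
\]
\end{lemma}

\begin{proof}
Write $X=X(\gamma)$, $Y=Y(\gamma')$, and write the union in the statement as $E\times E'$.
A polynomial $Q$ of degree at most $n$ satisfies $\sup_U|Q|\le2^n\sup_{U/2}|Q|$.
Hence Proposition~\ref{prop:small}(a) gives $\sup_U|Q|\le2^{n/\kappa}\sup_X|Q|$, and then
\begin{equation}\label{eq:BW}
\sup_E|Q|\le2^{nh_l/\kappa}\sup_X|Q|.
\end{equation}
Choose points $x_i\in X$ maximizing the modulus of the Vandermonde determinant in degree $n$, which is nonzero by Lemma~\ref{lem:dense}.
The corresponding Lagrange polynomials $\ell_i$ are bounded by $1$ on $X$, and there are at most $p_n=(n+1)^{d_u}$ of them.
Choose $z^i\in[w]$ with $\hat x$-coordinate $x_i$ and set
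\[
G_n(x,y)=\sum_i\ell_i(x)\,q^s_{z^i}(y).
\]
The hypothesis at $[z,z^i]$ says that $q^s_{z^i}(\hat y)$ is within $e^{-P}$ of $q^u_z(x_i)$.
On $X$, the function $q^u_z$ is within $10^{-n}$ of its Taylor polynomial.
Therefore $|G_n(\hat z)-q^u_z(\hat x)|\le Cp_ne^{-n}$ for $n\le\lceil P\rceil$.

By~\eqref{eq:BW}, for $n<\lceil P\rceil$ the difference $G_{n+1}-G_n$ is bounded by $Cp_n2^{nh_l/\kappa}$ on $E\times V$, and by $e^{-n}$ times this on $E\times Y$.
So it is bounded by $Cp_n2^{nh_l/\kappa}e^{-(1-h_l)n}$ on $E\times E'$.
This is summable if $l$ is large, and we take $G=G_{\lceil P\rceil}$.
\end{proof}

The \emph{horizontal} of $z\in[w]$ is the set of segments in $B_w$ which begin on $W^u(z)$; it is parametrized by $x\in U$.
\emph{Verticals} are defined similarly and are parametrized by $y\in V$.

\begin{lemma}\label{lem:curved}
Let $T=|w|$ be large and let $0\le\eps\le e^{-T}$.
Suppose that we are given holomorphic functions $q^u_z$ on the horizontals and $q^s_z$ on the verticals, depending only on the past and future of $z$ respectively.
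Suppose that they are bounded by $1$ and differ by at most $\eps$ at $z$.
Then for $|u|=|v|=T$ there is a holomorphic $G$ on $B_{uwv}$, with $|G|\le C$, which is within $T^C\eps+e^{-T\lfloor\sqrt T\rfloor}$ of the given functions on all horizontals and verticals of $B_{uwv}$.
\end{lemma}

\begin{proof}
Let $k=\lfloor\sqrt T\rfloor$.
Suppose that on $B_{w'}$, where $w'$ extends $w$, we have subtracted a holomorphic function so that the data are bounded by $\delta$.
Put $\eta=\eps+\delta e^{-2T}$.
By Cauchy's estimate, $|q^u_z(\hat x)-q^s_z(\hat y)|\le\eta$.
Lemma~\ref{lem:straight} and another use of Cauchy's estimate give $G'$ with $|G'|\le C\delta$ which is within $CT^C\eta$ of the data on $[w']$.
(If $\eta\ge\delta/e$, take $G'=0$.)

By~\eqref{eq:nest}, $G'$ is defined on each box obtained by adding $l+1$ letters at both ends of $w'$.
Subtract $G'$ and apply Proposition~\ref{prop:small}(a) on each horizontal and vertical of such a box.
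Since $\delta/\eta\le e^{2T}$ and $Th_{k-l-1}\le1$, on the boxes with $k$ added letters at both ends the new data are bounded by
\[
CT^C\eta\le CT^C\eps+e^{-T}\delta.
\]
Start from $\delta=1$, repeat $k$ times, and let $G$ be the sum of the corrections.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Normalize so that $q$ and its extensions are bounded by $1$.
Let $C_*\ge3$ be an upper bound for $|G|$ in Lemma~\ref{lem:curved}.
Say that $S(T,P)$ holds if for each word $w$ of length $T$ there is a holomorphic $G_w$ on $B_w$ with $|G_w|\le C_*$ and $|G_w-q|\le e^{-P}$ on $[w]$.
Here $q$ is evaluated at the first letter of $w$.
Lemma~\ref{lem:curved} with $\eps=0$ gives $S(3T,\half T^{3/2})$ for large $T$.
We claim that, for $T$ larger than a constant $T_1$ and $k=\lfloor\sqrt T\rfloor$,
\begin{equation}\label{eq:descent}
S(T,P)\ \Longrightarrow\ S(T-2k,P'),\qquad P'=(1-3h_k)P-Ck-C\log P,
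\end{equation}
provided that $P,P'\ge1$.

Let $|w|=T-4k$ and $|u|=|v|=4k$.
Applying~\eqref{eq:equiv} along $u$, we convert $G_{uw}$ into an approximation $\widetilde G_{uw}$ to the value of $q$ at the first letter of $w$.
Both $G_{wv}$ and $\widetilde G_{uw}$ are bounded by $M=e^{Ck}$ and have error at most $Me^{-P}$.
For $z\in[uwv]$ set
\[
q^u_z=\widetilde G_{uw}(\,\cdot\,,\hat y),\qquad q^s_z=G_{wv}(\hat x,\,\cdot\,),
\]
in the coordinates of $B_w$.
These are defined on $U$ and $V$ by~\eqref{eq:nest}.
Proposition~\ref{prop:small}(b) on $B_{uwv}$, together with~\eqref{eq:nest}, shows that they differ at $\hat z$ by at most $2Me^{-(1-h_k)P}$.
Lemma~\ref{lem:straight} now gives $G$ with $|G|\le CM$ and
\[
|G(\hat z)-G_{wv}(\hat z)|\le CMP^Ce^{-(1-h_k)P}\quad\text{for }z\in[wv].
\]

Given $z\in[wv]$, let $u_1$ consist of the $l$ letters before $w$ and $v_1$ of the $4k+1$ letters after $w$.
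Then $G-G_{wv}$ is holomorphic on $\Pi_{u_1,v_1}\cong U\times V$, and we have bounded it on a product of two slices.
Apply Proposition~\ref{prop:small}(a) in each variable, with $k$ further letters of $z$.
The resulting domain contains $z$ by~\eqref{eq:nest}.
Hence $|G-q|\le e^{-P'}$ on $[w]$, and in particular $|G|\le2$ there.
By Proposition~\ref{prop:small}(b), $|G|\le2(CM)^{h_{k-l-1}}\le3$ on each box with $k$ letters added at both ends of $w$.
This proves~\eqref{eq:descent}.

Take $T_1$ so large that $\sum_{T>T_1}3h_{\lfloor\sqrt T\rfloor}\le\half$.
Start from $S(3T,\half T^{3/2})$ and apply~\eqref{eq:descent} until the length is at most $T_1$.
There are $O(\sqrt T)$ steps and the values of $k$ add up to $O(T)$, so $P$ stays above $\frac14T^{3/2}-CT$.
Thus $S(T_1,P)$ holds for every $P$, and Montel's theorem completes the proof.
\end{proof}

\section{Temporal distance}\label{sec:temp}

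We continue with the assumptions of Section~\ref{sec:small}.
Our first main result is the following.

\begin{theorem}\label{thm:gap}
Exactly one of the following holds.

(i) There exists $C_0>0$ such that $\omega(w)\ge e^{-C_0|w|}$ for every word $w$.

(ii) There exist $T_1$ and holomorphic functions $R_w$ on $B_w$, $|w|=T_1$, such that $\tau-R+R\circ\sigma$ is locally constant on $\Sigma$, where $R=\operatorname{Re}R_w$ on $[w]$.
\end{theorem}

In case (ii), $\omega$ vanishes on long words, so the alternatives exclude each other.
For the rest of the section we suppose that (i) fails.
Then for each $K$ there are arbitrarily long words with $\omega(w)\le e^{-K|w|}$.

Define uniformly bounded holomorphic functions on $W^s(z)$ and $W^u(z)$ by
\[
t^s_z(\zeta)=\sum_{n\ge0}\{\tau(f^n\zeta)-\tau(\sigma^nz)\},\qquad
t^u_z(\zeta)=-\sum_{n<0}\{\tau(f^n\zeta)-\tau(\sigma^nz)\}.
\]
Their graphs are the strong leaves of the flow.
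Up to additive constants they depend only on the future and past of $z$ respectively, and both satisfy $t_z=\tau+t_{\sigma z}\circ f+\text{const}$.
Let $\beta(z)$ be the covector at $\pi z$ which restricts to $dt^s_z$ and $dt^u_z$ on the two discs.
Then $\beta$ is continuous and
\begin{equation}\label{eq:beta}
\beta(z)=d\tau+Df^*\beta(\sigma z).
\end{equation}
Forms on $B_w$ are expressed in the initial chart.

\begin{lemma}\label{lem:exact}
For each $K$ there are arbitrarily long words $w$ with holomorphic functions $G$ on $B_w$ such that $|dG|\le e^{C|w|}$ on $\half B_w$ and $|dG-\beta|\le e^{-K|w|}$ on $[w]$.
The constant $C$ is independent of $K$.
\end{lemma}

\begin{proof}
Take a long word $w'$ with $\omega(w')\le e^{-K'|w'|}$, and fix $z^*\in[w']$.
On the horizontal of $z$ take $t^u_z(\zeta_0)$, adjusted by a constant to agree with $t^s_{z^*}$ at $[z,z^*]$.
On its vertical take $t^s_z(\zeta_0)$, adjusted to agree with $t^u_{z^*}$ at $[z^*,z]$.
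At $z$ these functions differ by $\Delta(z^*,z)$.
Lemma~\ref{lem:curved} gives a bounded function $G$ on $B_w$, where $|w|=3|w'|$, which is within $e^{-(K'-1)|w'|}$ of them.
Apply Cauchy's estimate along horizontals and verticals.
Passing to the initial chart costs a factor $e^{C|w|}$, so it suffices to take $K'$ large.
\end{proof}

\begin{lemma}\label{lem:betasep}
The function $\beta$ is separately analytic.
\end{lemma}

\begin{proof}
By symmetry it is enough to consider $W^u(z)$.
Take $w$ from Lemma~\ref{lem:exact} with $K$ large, and let $T=|w|$, $k=\lfloor\sqrt T\rfloor$.
Choose $z'$ whose past ends with $w$, followed by a nonempty connecting word of fixed length, followed by $z_{-k}\cdots z_0$.
Transport $dG$ forwards by~\eqref{eq:beta} along the orbit of $z'$.
One step after the end of $w$, we obtain a holomorphic covector field along the unstable disc which is bounded by $e^{CT}$ and is within $e^{-T}$ of $\beta$ on the slice.

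Suppose that such a field is bounded by $M\ge1$ and is within $1$ of $\beta$ on the slice.
As $\beta$ is bounded, Proposition~\ref{prop:small}(a) bounds the field by $CM^{1-\kappa}$ on $\half U$.
So each further step replaces $M$ by $CM^{1-\kappa}$, while it multiplies the error by at most $C$.
On $W^u(z')$ the field is therefore bounded by a constant independent of $T$ and $z$, and its error is at most $C^ke^{-T}$.
Let $T\to\infty$, and use Montel's theorem and the continuity of $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Proposition~\ref{prop:sep}, $\beta$ is given on each cylinder of length $T_1$ by a bounded holomorphic $1$-form $\beta_w$ on $B_w$.
By Proposition~\ref{prop:small}(b), a holomorphic function on a box is determined by its values on the cylinder.
Hence these forms satisfy~\eqref{eq:beta} on the boxes of length $T_1+1$.
It follows that $\Omega(z)=d\beta_w(\pi z)$ is continuous on $\Sigma$ and satisfies $\Omega(z)=Df^*\Omega(\sigma z)$.

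Let $w'$ and $G$ be as in Lemma~\ref{lem:exact}, with $T=|w'|$, and let $w$ consist of the first $T_1$ letters of $w'$.
Apply Proposition~\ref{prop:small}(b) to $\beta_w-dG$ on the boxes with one letter added at both ends of $w'$.
By Cauchy's estimate, $|\Omega|\le e^{(C-\kappa K)T}$ on $[w']$.
Given $z$, choose $z'$ as in the proof of Lemma~\ref{lem:betasep}, with the same future as $z$.
Invariance gives $|\Omega(z')|\le e^{(C-\kappa K)T}$.
Taking $K$ large and letting $T\to\infty$, we find that $\Omega(z)=0$.

Thus $d\beta_w=0$, and $\beta_w=dR_w$ because $B_w$ is biholomorphic to a polydisc.
By~\eqref{eq:beta}, $\tau-R+R\circ\sigma$ is constant on cylinders of length $T_1+1$.
\end{proof}

\section{Critical scales}\label{sec:crit}

In this section we suppose in addition that case (i) of Theorem~\ref{thm:gap} holds.
The real parameter $b$ is a frequency, and $|b|$ is large.

\begin{defn}
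A word $w$ is \emph{critical}, with constant $A_*$, if
\[
A_*^{-1}\le|b|\,\omega(w)\le1,\qquad|b|\,\omega(uwv)\le A_*2^{-|u|-|v|}\quad\text{for all }u,v.
\]
\end{defn}

\begin{prop}\label{prop:crit}
There exist $A_*,C_1,c_1>0$ such that, for all large $|b|$ and all $z\in\Sigma$, there are at least $c_1\log|b|$ values of $i$ for which some word $z_i\cdots z_j$ with $0\le i\le j\le C_1\log|b|$ is critical.
\end{prop}

The lower bound in (i) is not enough by itself, since $\omega$ could jump from far above $1/|b|$ to far below it.
Most of the proof is concerned with controlling such jumps.

Let $m=\lfloor\log|b|/(6C_0)\rfloor$ and $n=Nm$.
By~\eqref{eq:upper}, we can fix $N\ge4$ so that $\omega(w)\le1/|b|$ for $|w|\ge n/2$.
Fix $z$ and write $\omega(i,j)=\omega(z_i\cdots z_j)$.
After a shift, it suffices to find critical words with $-2m\le i\le-m$ and $m\le j<n$.
In this range
\[
\omega(i,j)\ge\varpi:=e^{-4C_0n},\qquad\text{and}\qquad\omega(i,j)>1/|b|\ \text{ if }j\le2m.
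\]
All constants below are independent of $b$ and $z$.

Let $\Sigma_j^+$ be the set of futures $\xi$ beginning with $z_0\cdots z_j$, and $\Sigma_i^-$ the set of pasts $\alpha$ ending with $z_i\cdots z_0$.
Write $\Delta_z(\alpha,\xi)$ for the temporal distance between $z$ and the sequence with past $\alpha$ and future $\xi$.
Every value of $\Delta$ on the cylinder is a mixed second difference of $\Delta_z$, so
\begin{equation}\label{eq:four}
\tfrac14\omega(i,j)\le\sup\nolimits_{\Sigma_i^-\times\Sigma_j^+}|\Delta_z|\le\omega(i,j).
\end{equation}

\subsection*{Functions of discs}
A \emph{lifted stable disc} is a holomorphic map $(\gamma',t):V\to\C^{d_u}\times\C$.
Norm such maps by the larger of the supremum and the Lipschitz constant, and let $\cD$ be the open unit ball.
Under the backward graph transform, replace $t$ by $\tau+t\circ f$ minus its value at $y=0$.
This defines a holomorphic map $\cD\to\half\cD$.
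Its image is relatively compact, since it consists of maps which extend boundedly to $2V$.
Each future gives an element $(W^s,t^s)$ of $\half\cD$, normalized in the same way.
If two futures share $k$ letters then, by~\eqref{eq:hyp}, these elements are within $C3^{-k}$.

For a function $F$ on $\Sigma_j^+$, let $N_j(F)=\sup_{\Sigma_j^+}|F|$.
Let $S_j(F)$ be the infimum of $\sup_\cD|\Phi|$ over all holomorphic $\Phi$ such that $F(\xi)$ is the value of $\Phi$ at the lifted disc of $\sigma^j\xi$.
Then $N_j\le S_j\le S_{j-1}$, and
\begin{equation}\label{eq:osc}
|F(\xi)-F(\xi')|\le C3^{-k}S_j(F)\quad\text{if }\xi,\xi'\in\Sigma_j^+\text{ agree up to time }j+k.
\end{equation}
By the Arzel\`a--Ascoli theorem, the unit ball of $S_{j-1}$ is relatively compact in the Banach space defined by $S_j$.
On this space $N_j$ is a continuous norm.
There are only finitely many pairs $z_{j-1}z_j$, so for each $A$ there exists $C(A)$ such that
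\begin{equation}\label{eq:compact}
S_{j-1}(F)\le AS_j(F)<\infty\quad\Longrightarrow\quad S_j(F)\le C(A)N_j(F).
\end{equation}
Define $N_i^-$ and $S_i^-$ symmetrically for functions on $\Sigma_i^-$.

Fix an integer $D\ge12C_0N$.
Let $\gamma_0$ be the graph transform along $z_{-m}\cdots z_0$ of an unstable disc, to be chosen below.
For a future $\xi$, let $J(\xi)=(x,\mathbf c)$, where $x$ is the first coordinate of the point $\gamma_0\cap W^s(\xi)$, and $\mathbf c$ lists the Taylor coefficients of orders $1,\dots,D$ of the lifted disc at that point.
Let $\cP$ be the space of polynomials in $J$ of degree at most $D$, with a fixed norm $|\cdot|$.
Viewing $Q\in\cP$ as a function of $\xi$, we have $S_0(Q)\le C|Q|$.

\begin{lemma}\label{lem:rank}
There are $Q_\alpha\in\cP$, $\alpha\in\Sigma^-_{-m}$, such that $|\Delta_z(\alpha,\xi)-Q_\alpha(\xi)|\le\varpi^3$ for $\xi\in\Sigma_m^+$.
Moreover, $S^-_{-m}(\alpha\mapsto\ell(Q_\alpha))\le Cm|\ell|$ for each linear functional $\ell$ on $\cP$.
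\end{lemma}

\begin{proof}
Given a lifted unstable disc $(\gamma,t^u)$ at time $-m$ and a lifted stable disc $(\gamma',t^s)$ at time $0$, let $(\zeta_i)$ be the segment joining them along $z_{-m}\cdots z_0$, and set
\[
\Phi=-t^u(\zeta_{-m})+\sum_{i=-m}^{-1}\tau(\zeta_i)+t^s(\zeta_0).
\]
Then $\Delta_z$ is a mixed second difference of $\Phi$.
The point $\zeta_0$ is within $C10^{-m}$ of $\gamma_0\cap\gamma'$.
Replace the lifted stable disc by its Taylor polynomial of degree $D$ at that point, and discard the constant term of $t^s$.
This changes $\Phi$ by a function of $\xi$ alone plus $O(10^{-Dm})$.

The new function is holomorphic in the lifted unstable disc and in $J$, for $J$ in a neighbourhood of $J(z)$ of fixed size, and it is bounded by $Cm$.
On $\Sigma_m^+$ we have $|J-J(z)|\le C3^{-m}$.
So its Taylor polynomial of degree $D$ in $J$ has error $O(m3^{-Dm})=o(\varpi^3)$.
Let $Q_\alpha$ be the mixed difference of this polynomial based at $z$.
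\end{proof}

The second part of the next lemma is a discrete version of Gehring's argument~\cite{Ge}.

\begin{lemma}\label{lem:seq}
(a) Let $|\cdot|_j$ be a nonincreasing sequence of norms on $\C^d$, with \emph{drops} $\delta_j=\log\sup_Q|Q|_j/|Q|_{j+1}$.
Then
\[
\sum_{j\le i<j'}\delta_i\le2d\Bigl(j'-j+\log\sup_Q|Q|_j/|Q|_{j'}\Bigr).
\]

(b) Suppose that $d_0,\dots,d_{n-1}\ge1$ satisfy $\sum d_j\le Cn$ and $\sum_{j\le i<j'}d_i\le C(j'-j)d_j$ for all $j<j'\le n$.
Then for each $\eps>0$ there exists $A$, depending only on $\eps,C,N$, such that $\sum_{j\ge m,\ d_j>A}d_j\le\eps n$.
\end{lemma}

\begin{proof}
(a) Take a vector on the unit sphere of $|\cdot|_j$ which realizes $\delta_j$.
Consider the central section of this ball parallel to a real supporting hyperplane at the vector; it is the largest of the parallel sections.
The next ball contains the double cone over this section with vertices at $\pm e^{\delta_j}$ times the vector.
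So the volume grows by a factor at least $e^{\delta_j}/(2d)$.
From $j$ to $j'$ it grows by at most $(\sup|Q|_j/|Q|_{j'})^{2d}$.

(b) There exists $j_0<m$ with $d_{j_0}\le CN$.
For $A\ge CN$, let $n(A)$ be the number and $s(A)$ the sum of the terms $d_j>A$ with $j>j_0$.
Each maximal run of such terms is preceded by a term at most $A$, so $s(A)\le2CA\,n(A)$.
Hence
\[
s(A)-s(4CA)\ge A\,n(A)-A\,n(4CA)\ge\frac{s(A)}{2C}-\frac{s(A)}{4C}.
\]
Thus $s(4CA)\le(1-\frac1{4C})s(A)$, and we iterate.
\end{proof}

\subsection*{Linear relations between jets}
We now make the action on jets linear.
Consider polynomials in increments of $(x,y,t)$, modulo terms of degree greater than $D$.
Restriction to a lifted disc with jet $\mathbf c$ is a linear map onto the corresponding space of polynomials in $y$.
The maximal minors of its matrix include $1$ and, up to sign, all entries of $\mathbf c$.
Let $\Theta(\mathbf c)$ be the $D$th tensor power of the vector of minors; it lies in a fixed vector space $E$.
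Then each $Q\in\cP$ can be written
\[
Q(x,\mathbf c)=\langle a_0(x),\Theta(\mathbf c)\rangle,
\]
where the polynomial $a_0:U\to E^*$ depends linearly on $Q$.

The lifted map $(\zeta,t)\mapsto(f\zeta,t-\tau(\zeta))$ acts on truncated polynomials by an invertible matrix which is holomorphic in $\zeta$.
Hence the jets of a lifted disc at $\zeta$ and of its image at $f\zeta$ satisfy
\[
\Theta(\mathbf c)=\chi\,\mathbf A(\zeta)\Theta(\mathbf c'),
\]
where $\mathbf A^{\pm1}$ are bounded and holomorphic.
The scalar $\chi$ is a fixed power of the Jacobian of $f$ along the disc in the coordinate $y$, so it is bounded away from $0$ and $\infty$.

Let $\gamma_j$ be the graph transforms of $\gamma_0$ along $z$.
Transport $a_0$ to $\gamma_j$ by composing with the inverse dynamics and multiplying at each step by $\mathbf A^*$ and by the value of $\chi$ for the future of $z$.
Call the result $a_j:U\to E^*$.
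Products of $\chi$ up to time $j$ have bounded distortion on $\Sigma_j^+$.
So $N_j(Q)$ is comparable, with uniform constants, to the supremum of $|\langle a_j,\Theta\rangle|$ over the slice of $\gamma_j$.

A \emph{relation} on an unstable disc $\gamma$ is a holomorphic map $a:U\to E^*$ such that $\langle a,\Theta\rangle=0$ at $\gamma\cap W^s(\xi)$ for every future $\xi$.
Transport takes relations to relations.
Let $r\ge0$ be the largest integer for which some unstable disc carries relations $a^1,\dots,a^r$ with
\[
s=a^1\wedge\dots\wedge a^r\not\equiv0.
\]
(If $r=0$, then $s=1$.)
Fix such a disc and relations once and for all; after one graph transform they are bounded.
We choose $\gamma_0$ to be the transform of this disc along a connecting word of fixed length followed by $z_{-m}\cdots z_0$.
Let $s_j$ be the transport of $s$ to $\gamma_j$, and let $\|\cdot\|$ denote the supremum on $U$.

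\begin{lemma}\label{lem:proxy}
Suppose that $\nu(\log|s_j|)\le A$, and let $Q\in\cP$.

(a) If $S_j(Q)\le AN_j(Q)$, then $N_j(Q)\le C(A)\|s_j\wedge a_j\|/\|s_j\|$.

(b) If $s_j\wedge a_j\not\equiv0$ and $\nu(\log|s_j\wedge a_j|)\le A$, then $\|s_j\wedge a_j\|/\|s_j\|\le C(A)N_j(Q)$.
\end{lemma}

\begin{proof}
We omit the index $j$ from $s$ and $a$, and write $\iota$ for contraction.

(a) On the slice, $\iota_\Theta s=0$, so $\iota_\Theta(s\wedge a)=\pm\langle a,\Theta\rangle s$.
By~\eqref{eq:osc}, $|Q|\ge\half N_j(Q)$ on a subcylinder whose additional length is bounded in terms of $A$.
By~\eqref{eq:three} and Proposition~\ref{prop:small}(a), $|s|\ge\|s\|/C(A)$ at some point of the corresponding part of the slice.
Evaluate the identity there.

(b) Otherwise there is a sequence of examples, scaled so that $\|s\|=\|s\wedge a\|=1$, for which $\langle a,\Theta\rangle\to0$ uniformly on the slices.
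Pass to a subsequence along which the discs, $s$ and $s\wedge a$ converge.
The limits of $s$ and $s\wedge a$ are nonzero by the bounds on $\nu$.
Choose $e\in\bigwedge^rE$ such that the scalar function $\iota_es$ has nonzero limit, and put $a'=\iota_e(s\wedge a)$.
Then $a'$ converges, and it equals $\pm(\iota_es)a$ plus a holomorphic combination of the factors of $s$.
So its limit is a relation, and $s\wedge a'=\pm(\iota_es)\,s\wedge a$ has nonzero limit.

The limit of $s$ is pointwise decomposable.
If $r\ge1$, its contractions with $\bigwedge^{r-1}E$ are relations spanning the corresponding $r$-plane.
We have found $r+1$ independent relations on the limiting disc, contrary to the choice of $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
Choose $\lambda>0$ so that $\lambda^{-1}$ bounds all exterior powers of the one-step transport matrices.
Then
\[
\varsigma_j=\lambda^j\|s_j\|,\qquad\rho_j(Q)=\lambda^j\|s_j\wedge a_j\|
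\]
are nonincreasing, and their logarithmic drops from $j$ to $j+1$ bound $\nu(\log|s_j|)$ and $\nu(\log|s_j\wedge a_j|)$.
The matrices have bounded inverses, so~\eqref{eq:three} gives $e^{-C_2n}\le\varsigma_j\le e^{C_2n}$ for $0\le j\le n$ and some constant $C_2$.
In the same way, if $\rho_j(Q)\ne0$,
\begin{equation}\label{eq:A1}
\log\frac{\rho_j(Q)}{\rho_{j'}(Q)}\le C(j'-j)\Bigl(1+\log\frac{\rho_j(Q)}{\rho_{j+1}(Q)}\Bigr).
\end{equation}

Let $K=4C_0+C_2+3$, and consider on $\cP$ the two sequences of norms
\[
\max\{S_j(Q),e^{-Kn}|Q|\},\qquad\max\{\rho_j(Q),e^{-Kn}|Q|\}.
\]
Let $\delta_j$ be the drops of the first and $d_j-1$ those of the second.
By Lemma~\ref{lem:seq}(a), both have sum $O(n)$.
By the same lemma and~\eqref{eq:A1}, the $d_j$ satisfy the hypotheses of Lemma~\ref{lem:seq}(b).

Call $j\in[m,n)$ \emph{good} if $\delta_{j-1}$, $d_j$ and $\log(\varsigma_j/\varsigma_{j+1})$ are at most $A$.
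There are $O(n/A)$ other values of $j$.
So by Lemma~\ref{lem:seq}(b) we can fix $A$ such that
\begin{equation}\label{eq:bad}
\sum_{j\in[m,n)\text{ not good}}d_j\le m/12.
\end{equation}
By~\eqref{eq:compact}, for good $j$ and all $Q\in\cP$,
\begin{equation}\label{eq:right}
S_j(Q)\le C(A)N_j(Q)+e^{-Kn}|Q|.
\end{equation}
Apply Lemma~\ref{lem:seq}(a) and~\eqref{eq:compact} in the same way on the dual of $\cP$.
We find at least $m/2$ values $i\in[-2m,-m]$, also called good, such that
\begin{equation}\label{eq:left}
S_i^-(\ell(Q_\alpha))\le CN_i^-(\ell(Q_\alpha))+e^{-Kn}|\ell|\quad\text{for all }\ell.
\end{equation}

Let $i,j$ be good and $w=z_i\cdots z_j$.
Use~\eqref{eq:osc} and~\eqref{eq:right} in the future variable.
Then use~\eqref{eq:left} and~\eqref{eq:osc} in the past variable, with $\ell$ the difference of two evaluations.
It follows that the mixed differences of $Q_\alpha(\xi)$ on $[uwv]$ are at most $C(A)3^{-k}\omega(w)$, where $k=|u|+|v|$.
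By Lemma~\ref{lem:rank} and~\eqref{eq:upper},
\begin{equation}\label{eq:equi}
\omega(uwv)\le C(A)3^{-k}\omega(w)+C\min\{\varpi^3,3^{-k}\}\le C(A)2^{-k}\omega(w).
\end{equation}

Next let $j<j'$ be consecutive good times, and call $W=\sum_{j<t<j'}d_t$ the weight of this gap.
By~\eqref{eq:four}, there exists $\alpha\in\Sigma_i^-$ such that $Q=Q_\alpha$ satisfies
\[
N_j(Q)\ge\omega(i,j)/8\ge e^{-(4C_0+1)n}|Q|.
\]
By~\eqref{eq:right} and Lemma~\ref{lem:proxy}(a), $N_j(Q)\le C(A)\rho_j(Q)/\varsigma_j$.
By the choice of $K$ and~\eqref{eq:bad}, $\rho_t(Q)$ therefore stays above $e^{-Kn}|Q|$ for $j\le t\le j'+1$.
Hence $\rho_j(Q)\le e^{A+W}\rho_{j'}(Q)$, and Lemma~\ref{lem:proxy}(b) applies at $j'$.
As $\varsigma_{j'}\le\varsigma_j$, we obtain
\begin{equation}\label{eq:jump}
\omega(i,j)\le C(A)e^W\omega(i,j').
\end{equation}

The first good time is at most $2m$ and the last is at least $n/2$.
So for each good $i$ there is a gap with $\omega(i,j)>1/|b|\ge\omega(i,j')$.
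If $i<i'$ share this gap, then~\eqref{eq:equi} and~\eqref{eq:jump} give
\[
1<|b|\,\omega(i,j)\le C(A)2^{-(i'-i)}e^W.
\]
Thus there exists $W_0$, depending on $A$, such that a gap of weight $W\ge W_0$ serves at most $3W$ values of $i$.
By~\eqref{eq:bad}, such gaps account for at most $m/4$ values.
For each remaining good $i$, the word $z_i\cdots z_{j'}$ is critical by~\eqref{eq:equi} and~\eqref{eq:jump}, with $A_*=C(A)e^{W_0}$.
\end{proof}

\section{Exponential mixing}\label{sec:mix}

We return to the assumptions of the introduction and prove our main result.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a nondegenerate basic set of a real-analytic flow.
The following are equivalent.
\begin{enumerate}
\item[(a)] Some equilibrium state on $\Lambda$ is exponentially mixing.
\item[(b)] Every equilibrium state on $\Lambda$ is exponentially mixing.
\item[(c)] The roof function is not cohomologous to a locally constant function.
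\item[(d)] There exists $C_0>0$ such that $\omega(w)\ge e^{-C_0|w|}$ for every word $w$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:gap} shows that (c) and (d) are equivalent, and clearly (b) implies (a).
We first prove that (d) implies (b).

We use the usual reduction to the one-sided shift $\Sigma^+$; see~\cite{PP}.
The roof function is cohomologous to a H\"older function $r$ on $\Sigma^+$.
The equilibrium state corresponds to a Gibbs measure $\mu^+$, with positive H\"older weights $p$ satisfying $\sum_ap(a\xi)=1$.
Choose $\theta\in(\half,1)$ so that $p$ and $r$ are Lipschitz for the symbolic metric with parameter $\theta$, and write $|\cdot|_\theta$ for the Lipschitz constant.
Set
\[
\cL_sF(\xi)=\sum_ap(a\xi)e^{sr(a\xi)}F(a\xi),\qquad\|F\|_b=\max\{|F|_\infty,|F|_\theta/|b|\}.
\]
Write $p_L$ for the product of the weights along $L$ steps.

We recall the criterion of Pollicott and Dolgopyat~\cite{Po,Do,Do2}.
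Suppose that, for each such $\theta$, there are $a_0,C>0$ such that $\|(I-\cL_{a+ib})^{-1}\|_b\le|b|^C$ for $|a|\le a_0$ and all large $|b|$.
Then the suspension flow, and hence the flow on $\Lambda$, is exponentially mixing.

\begin{lemma}\label{lem:dolg}
Assume (d).
There exist $C,c>0$ such that for all large $|b|$ there is $n\le C\log|b|$ with $\int|\cL_{ib}^nF|\,d\mu^+\le|b|^{-c}\|F\|_b$ for all $F$.
\end{lemma}

\begin{proof}
Let $\|F\|_b\le1$ and $F_t=\cL_{ib}^tF$.
For $\xi,\xi'\in[w]$ and a sequence $\alpha$ which may precede them, let $\alpha_k$ be the last $k$ letters of $\alpha$ and put
\begin{gather*}
\delta_\alpha(\xi,\xi')=\sum_{k\ge1}\{r(\alpha_k\xi)-r(\alpha_k\xi')\},\\
D_t(\xi,\xi')=\sup_\alpha\bigl|F_t(\xi)-e^{ib\delta_\alpha(\xi,\xi')}F_t(\xi')\bigr|.
\end{gather*}
Note that $\delta_\alpha(\xi,\xi')-\delta_{\alpha'}(\xi,\xi')=\Delta(\alpha\xi,\alpha'\xi')$.
Clearly $D_0(\xi,\xi')\le C|b|\theta^{|w|}$.
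In the term of $\cL_{ib}$ belonging to the letter $a$, we may replace $\alpha$ by a sequence ending in $a$, changing the phase by at most $|b|\omega(w)$.
This gives
\[
D_t(\xi,\xi')\le\sum_ap(a\xi)D_{t-1}(a\xi,a\xi')+C\bigl(\theta^{|w|}+|b|\omega(w)\bigr)\cL_0|F_{t-1}|(\xi').
\]
Iterate this inequality and use bounded distortion.
If $w$ is critical, $|u|=L$ and $\xi,\xi'\in[uw]$, then
\begin{equation}\label{eq:LY}
D_t(\xi,\xi')\le C\theta^L\Bigl(|b|\theta^t+\sum_{k=1}^t\theta^k\cL_0^k|F_{t-k}|(\xi')\Bigr).
\end{equation}

Next we construct majorants $M_t\ge|F_t|$.
The constants $L$ and $0<\eta\le1-\theta^{1/2}$ will be chosen shortly.
Let $t_0$ be the least integer with $|b|\theta^{t_0/2}\le1$, and set $M_0=1$.
For $t\ge t_0+L$, call $\xi$ \emph{$t$-cancelling} if, for some word $u$ of length $L$,
\[
|F_t(\xi)|\le\cL_0^LM_{t-L}(\xi)-\eta\,p_L(u\xi)M_{t-L}(u\xi).
\]
In this case select the first such $u$ and let $M_t(\xi)$ be the right-hand side.
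In all other cases let $M_t(\xi)=\cL_0M_{t-1}(\xi)$.
Since $|F_t|\le\cL_0|F_{t-1}|$, induction on $t$ gives $M_t\ge(1-\eta)^t$ and $M_t\ge(1-\eta)^k\cL_0^k|F_{t-k}|$ for $0\le k\le t$.
So for $t\ge t_0$, estimate~\eqref{eq:LY} becomes
\begin{equation}\label{eq:LY2}
D_t(\xi,\xi')\le C\theta^LM_t(\xi'),
\end{equation}
with $C$ independent of $L$ and $\eta$.

Let $w$ be critical.
By the two conditions in the definition, there are pasts $\alpha,\alpha'$ and words $v,v'$ of a fixed length $L_1$ such that
\begin{equation}\label{eq:uni}
(2A_*)^{-1}\le|b\,\Delta(\alpha\xi,\alpha'\xi')|\le1\quad\text{for all }\xi\in[wv],\ \xi'\in[wv'].
\end{equation}
We claim that, for each $t\ge t_0+L$, one of the cylinders $[wv]$, $[wv']$ consists of $t$-cancelling points.
If not, choose $\xi\in[wv]$ and $\xi'\in[wv']$ which are not $t$-cancelling, and let $u=\alpha_L$, $u'=\alpha_L'$.
Then $|F_{t-L}|>(1-\eta)M_{t-L}$ at the four points $u\xi$, $u'\xi$, $u\xi'$, $u'\xi'$.
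Moreover, the arguments of the terms belonging to $u$ and $u'$ in $\cL_{ib}^LF_{t-L}(\xi)$ differ by $O(\sqrt\eta)$, and the same holds at $\xi'$.
By~\eqref{eq:LY2}, the arguments of the terms belonging to $u$ at $\xi$ and at $\xi'$ differ by $b\delta_\alpha(\xi,\xi')+O(\theta^L)$, and similarly for $u'$.
Hence
\[
b\,\Delta(\alpha\xi,\alpha'\xi')=O(\theta^L+\sqrt\eta)\pmod{2\pi}.
\]
This contradicts~\eqref{eq:uni} when $L$ is large and $\eta$ is small, and the claim is proved.

Let $n=t_0+L+\lceil C_1\log|b|\rceil$ and let $\xi$ have law $\mu^+$.
Call $t\le n$ a cancelling time if $\sigma^t\xi$ is $t$-cancelling.
By the definition of critical words, only boundedly many of those occurring in $\xi$ can share a left endpoint or a right endpoint.
So, by Proposition~\ref{prop:crit}, there are at least $c\log|b|$ right endpoints of critical words lying in $[t_0+L,n]$.
Read $\xi$ from left to right and stop at successive such endpoints, at least $L_1$ apart.
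At each stop, by the claim and the Gibbs property, the next $L_1$ letters make the left endpoint a cancelling time with conditional probability at least $c$.
By Azuma's inequality, outside a set of measure $|b|^{-c}$ there are at least $c\log|b|$ cancelling times.

Finally, unfold the definition of $M_n$, reading $\xi$ from time $n$ down to time $0$.
At each cancelling time that we meet, we read $L$ letters at once, and gain a factor $1-\eta$ if they form the selected word.
This has conditional probability at least $(\min p)^L$.
Let $Z$ be the number of cancelling times met and $Z'$ the number of gains.
Then
\[
\int M_n\,d\mu^+=\int(1-\eta)^{Z'}d\mu^+,\qquad\int(1-\eta)^{Z'}\bigl(1-\eta(\min p)^L\bigr)^{-Z}d\mu^+\le1.
\]
We meet at least a fraction $1/L$ of all cancelling times, so $Z\ge c\log|b|$ outside a set of measure $|b|^{-c}$.
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
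Assume (d).
We have the standard estimates~\cite{PP}
\[
|\cL_{ib}^kF|_\theta\le C|b||F|_\infty+\theta^k|F|_\theta,\qquad
|\cL_{ib}^kF|_\infty\le\int|F|\,d\mu^++Ce^{-ck}|F|_\theta.
\]
Combining them with Lemma~\ref{lem:dolg} gives $\|\cL_{ib'}^n\|_b\le|b|^{-c}$ for $n=\lceil C\log|b|\rceil$ and $|b'-b|\le1$.
The function $s\mapsto\log\|\cL_s^n\|_b$ is subharmonic, and is at most $C\log|b|$ on the disc $|s-ib|\le1$.
The two-constants theorem on each half of this disc yields $a_0>0$ such that $\|\cL_{a+ib}^n\|_b\le\half$ for $|a|\le a_0$.
Since $\|\cL_{a+ib}^k\|_b\le Ce^{Ck}$, the resolvent is bounded by a power of $|b|$.
This proves (b).

It remains to show that (a) fails in case (ii) of Theorem~\ref{thm:gap}.
This is Ruelle's obstruction; we give an argument which produces observables on $\Lambda$ itself.
Assign to a point $(z,t)$ of the suspension the phase $t-R(z)$.
The function $\tau-R+R\circ\sigma$ takes finitely many values, say $d$.
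So during a time $T\ge1$ the phase changes by an element of a set $I_T$ of cardinality at most $CT^d$.

By the form of $R$, on a small flow box $O$ there are finitely many analytic functions $\vartheta_k$, increasing at unit rate along the flow, such that the phase of every lift of a point of $O\cap\Lambda$ is given by one of them.
Choose $O\cap\Lambda$ nonempty and inside the flow box over a single cylinder.
Then we can arrange that each of its points has a lift with phase $\vartheta_1$.
Thus, if $\zeta$ and $\phi_T\zeta$ lie in $O\cap\Lambda$, then $\vartheta_k(\phi_T\zeta)-\vartheta_1(\zeta)\in I_T$ for some $k$.

Let $\mu$ be any equilibrium state and let $\delta=T^{-d-1}$.
Fix a Lipschitz function $F\ge0$ supported in $O$ with $\int F\,d\mu>0$.
By the pigeonhole principle, we can cut off $F$ to a set $\{|\vartheta_1-t_*|\le\delta\}$ so as to obtain $F_1\ge0$ with $\int F_1\,d\mu\ge c\delta$.
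Obtain $F_2\ge0$ by cutting off $F$ so that it vanishes where some $\vartheta_k$ is within $\delta$ of $t_*+I_T$, and is unchanged where all these distances exceed $2\delta$.
Since $\mu$ is flow invariant, $\int F_2\,d\mu\ge\int F\,d\mu-CT^d\delta\ge c$ for large $T$.
Both functions have Lipschitz norm $O(\delta^{-1})$, and $F_1\cdot F_2\circ\phi_T=0$ on $\Lambda$.
Their correlation at time $T$ therefore has modulus at least $c\delta^3$ times the product of their norms.
This excludes every superpolynomial rate, and in particular (a).
\end{proof}

\begin{rmk}
(a) For a transitive analytic Anosov flow, the conditions of Theorem~\ref{thm:main} hold exactly when the strong foliations are not jointly integrable.
Joint integrability makes $\omega$ vanish on long words.
Conversely, in case (ii), consider the continuous $1$-form which annihilates the strong bundles and equals $1$ on the generator.
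At each point it agrees with one of the finitely many forms $d\vartheta_k$, so it is Lipschitz and closed.
Whether such a flow can be topologically mixing is a separate topological question, which we do not address.

(b) We do not know whether condition~\eqref{eq:nd} can be dropped in dimension four or more.
\end{rmk}

\end{document}
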